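# Dat's functoriality conjecture for integral blocks of p-adic general linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe every block of smooth $\overline{\mathbb Z}_\ell$-representations of $\mathrm{GL}_n(F)$ as the module category of an explicit algebra defined in terms of Langlands parameters. We deduce Dat's functoriality conjecture for blocks, in every depth and for all primes $\ell\ne p$. The equivalences induce the Langlands transfer on irreducible representations and commute with parabolic induction. They are unique once required to preserve Whittaker models. The analogous results hold over $\overline{\mathbb Z}[1/p]$.

## 1. Introduction

### 1.1. The conjecture and earlier results

Let $F$ be a finite extension of $\mathbb Q_p$ with residue cardinality $q$, and let $\ell\neq p$ be a prime. A group of *GL-type* is a product $G=\prod_i\mathrm{GL}_{n_i}(F_i)$, with $F_i/F$ finite, viewed as a group over $F$.

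By Vignéras [V2] and Helm [H1], the blocks $\mathrm{Rep}_\phi(G)$ of smooth $\overline{\mathbb Z}_\ell$-representations are indexed by the restrictions $\phi$ of Langlands parameters to $I_F^\ell=\ker(I_F\to\mathbb Z_\ell(1))$.

**Conjecture** (Dat [D1, §1.2.2], [D2, §1.1.3]). *Let $\xi:{}^LG'\to{}^LG$ be an L-homomorphism of groups of GL-type such that $\xi(W_F)$ has bounded projection to $\hat G(\overline{\mathbb Q}_\ell)$. Let $\phi=\xi\circ\phi'$, and suppose that $\xi$ induces an isomorphism $C_{\hat G'}(\phi')\to C_{\hat G}(\phi)$. Then there is an equivalence $\mathrm{Rep}_{\phi'}(G')\simeq\mathrm{Rep}_\phi(G)$ inducing the Langlands transfer on irreducible $\overline{\mathbb Q}_\ell$-representations.*

To our knowledge, the best previous results are the following.

* Dat [D1] proved the analogue over $\overline{\mathbb Q}_\ell$, using Bushnell–Kutzko types.
* Dat [D2] constructed an equivalence when $\xi$ and $\phi'$ are tame, without compatibility with the transfer or with parabolic induction.
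* Chinello [Ch] reduced the $\ell$-modular blocks of $\mathrm{GL}_n$ and its inner forms to depth zero. Together with [D2], this gives abstract equivalences between blocks of $\mathrm{GL}_n$ and principal blocks.
* Dat and Fintzen [DF] reduced $\overline{\mathbb Z}[1/p]$-blocks of tame groups to depth zero. This covers all blocks of $\mathrm{GL}_n$ when $p>n$. They leave the compatibility of their equivalences with parabolic induction and Gelfand–Graev representations to future work.

On the structure of the blocks, the affine Schur algebra describes a subcategory of the principal $\ell$-modular block [V3]. There are also results on derived categories with field coefficients [BCHN, Ber, Zh, DF].

We prove the whole conjecture, as a consequence of a description of the integral abelian categories themselves.

### 1.2. Notation

We treat three choices of a coefficient ring $\Lambda$ and a normal subgroup $\Omega\subset W_F$:

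* **(a)** $\Lambda=\overline{\mathbb Z}_\ell$ and $\Omega=I_F^\ell$;
* **(b)** $\Lambda=\overline{\mathbb Q}_\ell$ and $\Omega=I_F$;
* **(c)** $\Lambda=\overline{\mathbb Z}[1/p]$ and $\Omega$ is the wild inertia group.

Let $\mathbb K$ be the fraction field of $\Lambda$, and put ${}^LG=\hat G(\mathbb K)\rtimes W_F$. Fix $\sqrt p\in\Lambda$ to normalize parabolic induction and the Langlands correspondence.

A *parameter* is a smooth homomorphic section $\varphi:W_F\to{}^LG$ with semisimple values. By Shapiro's lemma, its conjugacy class is a tuple of semisimple smooth representations $\varphi_i$ of the groups $W_{F_i}$. A *monodromy operator* for $\varphi$ is an element $N\in\mathrm{Lie}\,\hat G$ with $\mathrm{Ad}\,\varphi(w)N=|w|N$ for all $w$.

Write $\pi(\varphi,N)$ for the irreducible $\mathbb K$-representation attached to $(\varphi,N)$, and call $\varphi$ its parameter. The Langlands transfer along $\xi$ is
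$$\pi(\varphi',N')\longmapsto\pi(\xi\varphi',d\xi(N')).$$

An *$\Omega$-parameter* $\phi$ is the restriction of a parameter to $\Omega$. We attach to it:

* the centralizer $C=C_{\hat G}(\phi)$;
* the affine variety $\Phi$ of classes of parameters extending $\phi$;
* the direct factor $\mathrm{Rep}_\phi(G)$ of $\mathrm{Rep}_\Lambda(G)$ whose irreducible $\mathbb K$-representations are those with parameter in $\Phi$;
* the $\Lambda$-algebra $R$ of integral functions on $\Phi$, defined in §3.

Let $Y$ be the set of cocharacters $\lambda$ of $C$ that centralize some parameter extending $\phi$. Such a $\lambda$ gives gradings $\varphi_i=\bigoplus_k\varphi_{i,k}$. Put
$$M_\lambda=\prod_{i,k}\mathrm{GL}_{\dim\varphi_{i,k}}(F_i)\subset G,$$
with the diagonal blocks in order of increasing $k$. Let $i_\lambda$ be induction from $M_\lambda$ along the block upper triangular parabolic subgroup.

The centralizer of $\lambda$ in ${}^LG$ is ${}^LM_\lambda$, so $\phi$ defines an $\Omega$-parameter $\phi_\lambda$ of $M_\lambda$. Write $\Phi_\lambda$ and $R_\lambda$ for its variety and its ring. Forgetting the grading makes $R_\lambda$ an $R$-algebra.

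Finally, let $D_\lambda\subset\Phi_\lambda$ be the locus of parameters that admit a nonzero monodromy operator in $\mathrm{Lie}\,\hat G$ with $\lambda$-weights $\geq0$. Let $J_\lambda\subset R_\lambda$ be the ideal of functions vanishing on $D_\lambda$.

### 1.3. Results

**Theorem A.** *Let $\mathcal A_\phi$ be the category with set of objects $Y$ and morphisms*
$$\mathcal A_\phi(\lambda,\mu)=\{h\in\mathrm{Hom}_R(R_\lambda,R_\mu):h(J_\lambda)\subset J_\mu\}.$$
*Then $\mathrm{Rep}_\phi(G)$ is $R$-linearly equivalent to the category of contravariant $\Lambda$-linear functors from $\mathcal A_\phi$ to $\Lambda$-modules.*

Only finitely many pairs $(M_\lambda,\phi_\lambda)$ occur up to equivalence. Put $B=\bigoplus R_\lambda$ and $J=\bigoplus J_\lambda$, summing over representatives. The theorem says that $\mathrm{Rep}_\phi(G)$ is the category of right modules over the stabilizer of $J$ in $\mathrm{End}_R(B)$.

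For example, take the principal block of $\mathrm{GL}_2(F)$ in setting (b), and $\lambda$ regular. Then $R_\lambda=\mathbb K[x^{\pm1},y^{\pm1}]$ and $J_\lambda=(x-qy)$. If $\partial$ is the divided difference operator, then $\mathcal A_\phi(\lambda,\lambda)=R_\lambda\oplus R_\lambda(x-qy)\partial$. This is the affine Hecke algebra in its polynomial representation.

Call an L-homomorphism $\xi$ *integral* if, for all $w$ in a subgroup of finite index of $W_F$, the $\hat G$-component of $\xi(1,w)$ has its eigenvalues in $\Lambda^\times$. In setting (a) this follows from Dat's boundedness hypothesis. In setting (b) it is automatic. Let $\mathrm{Wh}$ denote the functor of Whittaker coinvariants.

**Theorem B.** *Let $\xi:{}^LG'\to{}^LG$ be an integral L-homomorphism of groups of GL-type. Let $\phi=\xi\phi'$, and suppose that $\xi$ induces an isomorphism of centralizers $C'\to C$. Then there is a $\Lambda$-linear equivalence*
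$$E:\mathrm{Rep}_{\phi'}(G')\longrightarrow\mathrm{Rep}_\phi(G)$$
*with the following properties.*

1. *It induces the Langlands transfer on irreducible $\mathbb K$-representations.*
2. *$\mathrm{Wh}\circ E\simeq\mathrm{Wh}$.*
3. *Let $\lambda'\in Y'$ and $\lambda=\xi\lambda'$. Then $E\circ i_{\lambda'}\simeq i_\lambda\circ E_\lambda$, where $E_\lambda$ is the equivalence attached to the restriction ${}^LM'_{\lambda'}\to{}^LM_\lambda$ of $\xi$.*
4. *Every $\Lambda$-linear equivalence satisfying (1) and (2) is isomorphic to $E$. In setting (b), condition (1) suffices.*

In setting (a), part (1) is Dat's conjecture. Part (4) answers the uniqueness question over $\overline{\mathbb Q}_\ell$ raised in [D1, §§1.1.2, 1.1.4]. It also shows that, under the hypotheses of the conjecture, every $\overline{\mathbb Q}_\ell$-linear equivalence inducing the transfer extends to the integral blocks, as suggested in [D1, §1.2.2].

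**Corollary C.** *For every $\phi$ there is an equivalence $\mathrm{Rep}_1(G_\phi)\simeq\mathrm{Rep}_\phi(G)$ with properties (1)–(4), where $G_\phi$ is of GL-type with dual group $C$. In setting (a) the source is a principal block. In setting (c) it is the depth zero category. There is no restriction on $p$.*

Being $\Lambda$-linear, these equivalences induce equivalences over every commutative $\Lambda$-algebra, such as $\overline{\mathbb F}_\ell$ in settings (a) and (c).

Even in the tame case, part (1) requires changing the known functors. Let $F'/F$ be totally ramified of degree $e$ prime to $\ell$. Base change for $\mathrm{GL}_1$ raises characters of $\mathbb F_q^\times$ to the power $e$, whereas the equivalence obtained by identifying the residue fields leaves them unchanged.

**Method.** Parabolically induced Gelfand–Graev representations are projective generators. We show that $\mathrm{Wh}$ is faithful on projectives and detects whether a morphism between them is integral. It then suffices to compute morphisms in characteristic zero and in codimension one. The deep input is the description of the integral centre by Helm and Moss [HM]. The strategy is modelled on Soergel's structure theorem [So] and on the description of Hecke algebras by conditions along divisors in [GKV].

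## 2. The Whittaker functor on projective objects

Fix a nondegenerate character $\psi:U\to\Lambda^\times$ of the upper unitriangular subgroup of $G$, and put $\mathrm{Wh}(V)=V_{U,\psi}$. We use the same notation for standard Levi subgroups. Twisted coinvariants under unipotent groups are exact. They commute with direct sums and with tensoring by $\Lambda$-modules.

We use five known facts. The first three are from [BZ, §§3–5]. Their proofs need only that $\Lambda$ contains $1/\sqrt p$ and the $p$-power roots of unity; see [V1, III.1] and [EH, §3.1].

**(W1)** Let $\mathrm{Mir}_n=T_n\rtimes\mathrm{GL}_{n-1}(F)$ be the mirabolic group, where $T_n\simeq F^{n-1}$ and $n\ge2$. If a smooth $\mathrm{Mir}_n$-module $V$ has $V_{T_n,\psi}=0$, then $T_n$ acts trivially on $V$.

**(W2)** Every nonzero smooth representation of $G$ has a Jacquet module, possibly itself, with nonzero Whittaker coinvariants. This follows by iterating (W1).

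**(W3)** For a standard parabolic subgroup $Q$, there is a natural isomorphism $\mathrm{Wh}(i_QW)\simeq\mathrm{Wh}(W)$.

**(W4)** The functor $i_Q$ is left adjoint to the Jacquet functor $r_{\bar Q}$ of the opposite parabolic subgroup [D0, DHKM].

**(W5)** On a direct factor of $\mathrm{Rep}_\Lambda(G)$ of bounded depth, $\mathrm{Wh}=\mathrm{Hom}_G(\Gamma,-)$ for a finitely generated projective object $\Gamma$. Over $\mathbb K$, the centre of the factor maps isomorphically to $\mathrm{End}_G(\Gamma_{\mathbb K})$.

For (W5), note that $\mathrm{Wh}(V)=(\text{c-ind}_U^G\psi^{-1}\otimes V)_G$. The bounded depth parts of $\text{c-ind}_U^G\psi^{-1}$ are finitely generated projective ([H2], [Ha, Appendix A]). We take for $\Gamma$ the dual of the relevant part over the Hecke algebra. The assertion about the centre is due to Bushnell and Henniart [BH].

**Lemma 2.1.** *Let $A$ be any $\Lambda$-module. Every nonzero subrepresentation $V$ of $C_c^\infty(G,A)$, under left translation, has $\mathrm{Wh}(V)\ne0$.*

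*Proof.* We first prove the statement with $\mathrm{Mir}_n$ in place of $G$, by induction on $n$. For $n=1$ the group is trivial.

Let $n\geq2$. The noncompact group $T_n$ fixes no nonzero compactly supported function, so $V_{T_n,\psi}\neq0$ by (W1). By exactness,
$$V_{T_n,\psi}\subset C_c^\infty(\mathrm{Mir}_n,A)_{T_n,\psi}\simeq C_c^\infty(\mathrm{GL}_{n-1}(F),A).$$
The isomorphism sends $f$ to $g\mapsto\int_{T_n}\psi(u)f(ug)\,du$. It is $\mathrm{Mir}_{n-1}$-equivariant up to the character $|\det|$, which is trivial on unipotent elements.

Restricting functions to a suitable coset $\mathrm{Mir}_{n-1}\,g$ maps $V_{T_n,\psi}$ onto a nonzero submodule of $C_c^\infty(\mathrm{Mir}_{n-1},A)$. By induction this submodule has nonzero Whittaker coinvariants, and they are a quotient of $\mathrm{Wh}(V)$.

The case of $\mathrm{GL}_n(F)$ follows by restricting functions to a coset of $\mathrm{Mir}_n$.

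For $G=G_1\times G_2$, write $C_c^\infty(G,A)=C_c^\infty(G_1,C_c^\infty(G_2,A))$. Then $\mathrm{Wh}_{G_1}(V)$ is nonzero. It is a submodule of $C_c^\infty(G_2,A')$, where $A'=\mathrm{Wh}_{G_1}C_c^\infty(G_1,A)$. We conclude by induction on the number of factors. ∎

**Proposition 2.2.** *Let $V$ and $P$ be smooth $\Lambda$-representations, with $P$ projective.*

1. *$\mathrm{Wh}$ is injective on $\mathrm{Hom}_G(V,P)$ and on $\mathrm{Hom}_G(V,P_{\mathbb K})$.*
2. *A morphism $f:V\to P_{\mathbb K}$ takes values in $P$ if and only if $\mathrm{Wh}(f)$ takes values in $\mathrm{Wh}(P)$.*

*Proof.* The object $P$ is a summand of a direct sum of modules $C_c^\infty(G/H,\Lambda)$ with $H$ open and pro-$p$. So, for any $\Lambda$-module $A$, the representation $P\otimes A$ embeds in $C_c^\infty(G,A')$ for a direct sum $A'$ of copies of $A$. By Lemma 2.1 and exactness, a morphism $V\to P\otimes A$ killed by $\mathrm{Wh}$ has zero image.

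Take $A=\Lambda$ and $A=\mathbb K$ for (1), and $A=\mathbb K/\Lambda$ for (2). ∎

We recover a theorem of Helm [H2] for our coefficient rings.

**Corollary 2.3.** *The centre of a direct factor of bounded depth is $\mathrm{End}_G(\Gamma)$.*

*Proof.* The integral centre embeds in the centre over $\mathbb K$, hence in $\mathrm{End}_G(\Gamma)$. Conversely, by (W5) an element $z\in\mathrm{End}_G(\Gamma)$ defines a central element over $\mathbb K$. For $P$ projective, it acts on $\mathrm{Wh}(P_{\mathbb K})=\mathrm{Hom}_G(\Gamma,P_{\mathbb K})$ by precomposition, so it preserves $\mathrm{Wh}(P)$. By Proposition 2.2 it preserves $P$. ∎

## 3. Parameters and the centre

Put $\overline W=W_F/\Omega$. The next lemma is standard Clifford theory; compare [D1, H3].

**Lemma 3.1.** *There are a parameter $\varphi_0$ extending $\phi$ and an identification $C=\prod_j\mathrm{GL}_{m_j}$ such that:*

* *$\varphi_0(w)=(1,w)$ on a subgroup of finite index;*
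* *$\varphi_0(W_F)$ acts on $C$ by permuting the coordinates $j$.*

*Proof.* We may assume $G=\mathrm{GL}_n(F_1)$. By Shapiro's lemma [D1, Cor. 2.3.3], the class of $\phi$ corresponds to a representation of $\Omega_1=\Omega\cap W_{F_1}$. Let $\tau$ run over representatives of the $W_{F_1}$-orbits of its irreducible constituents. Let $m_\tau$ be the multiplicity of $\tau$, and let $W_\tau\subset W_{F_1}$ be its stabilizer.

The inertia group of $W_\tau$ is an extension of a procyclic group by $\Omega_1$, and these two groups have coprime pro-orders. So $\tau$ has a unique extension to this inertia group whose determinant has order prime to the pro-order of the procyclic quotient. By uniqueness it is Frobenius-stable, so it extends to a representation $\tilde\tau$ of $W_\tau$. After an unramified twist, $\tilde\tau$ has finite image.

Let $\varphi_0$ correspond to $\bigoplus_\tau\mathrm{Ind}_{W_\tau}^{W_{F_1}}\tilde\tau^{\oplus m_\tau}$. Then
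$$C=\prod_\tau\ \prod_{W_F/\Omega W_\tau}\mathrm{GL}_{m_\tau},$$
and the stabilizer of each factor acts trivially on that factor. ∎

Thus $C$ has a split model over $\Lambda$, with an action of $\overline W$ preserving the standard pinning. Let $F_\tau$ be the field with Weil group $\Omega W_\tau$, and put $G_\phi=\prod_\tau\mathrm{GL}_{m_\tau}(F_\tau)$. The map $(c,w)\mapsto c\,\varphi_0(w)$ is an integral L-homomorphism ${}^LG_\phi\to{}^LG$. It satisfies the hypothesis of Theorem B for the trivial $\Omega$-parameter. **Hence Theorem B implies Corollary C.**

### 3.1. The ring $R$

The parameters extending $\phi$ are the maps $c\,\varphi_0$, where $c$ is a smooth semisimple cocycle $\overline W\to C(\mathbb K)$. Let
$$W^0=\langle f,s\mid fsf^{-1}=s^q\rangle.$$
Map it to $\overline W$ by sending $f$ to an arithmetic Frobenius element and $s$ to a topological generator of inertia. The cocycles of $W^0$ form a closed $\Lambda$-subscheme $Z^1(W^0,C)$ of $C\times C$.

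In settings (a) and (b), define
$$R=\text{the image of }\Lambda[Z^1(W^0,C)]^C\text{ in the ring of functions on }\Phi.\tag{3.1}$$
In setting (b), this is the full coordinate ring of $\Phi$.

In setting (c), each embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_\ell$ with $\ell\ne p$ turns $\Phi$ into a finite disjoint union of varieties of setting (a). Define $R$ as the ring of regular functions that are integral on all these pieces, for all such embeddings.

**Theorem 3.2** (Bernstein, Helm, Helm–Moss). *We have $\mathrm{Rep}_\Lambda(G)=\prod_\phi\mathrm{Rep}_\phi(G)$, and the centre of $\mathrm{Rep}_\phi(G)$ is $R$. A function acts on $\pi(\varphi,N)$ by its value at $\varphi$.*

Here is how this formulation follows from the published ones. In setting (b), it is Bernstein's theorem [Be] combined with the Langlands correspondence.

For $\mathrm{GL}_n$ over the Witt vectors $W(\overline{\mathbb F}_\ell)$, the decomposition is in [H1]. The main theorem of [HM], conjectured in [H3], identifies the centre of a block with
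$$\bigotimes_\tau\mathcal O(X_\tau)^{\mathrm{GL}_{m_\tau}},$$
compatibly with the Langlands correspondence. Here $X_\tau$ is the connected component of $(1,1)$ in the scheme of pairs of invertible matrices with $ASA^{-1}=S^{q_\tau}$, and $q_\tau$ is the residue cardinality of $F_\tau$. The matrices $A,S$ give the action of Frobenius and of a generator of inertia on the multiplicity space of $\tilde\tau$.

This ring of functions is independent of the choices [H3]. It is stable under twisting by characters with unit values, so the normalization of the correspondence does not matter. By Shapiro's lemma for $W^0$, it is the ring (3.1).

By Corollary 2.3 and [H2], the centre is $\mathrm{End}_G(\Gamma)$. Its formation therefore commutes with extension of scalars and with products of groups. The same holds for the rings of invariants under flat extensions. Both $W(\overline{\mathbb F}_\ell)$ and $\overline{\mathbb Z}_\ell$ map faithfully flatly to the ring of integers of $\mathbb C_\ell$, and setting (a) follows.

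Finally, a central element over $\overline{\mathbb Q}$ is integral exactly when it preserves $C_c^\infty(G,\overline{\mathbb Z}[1/p])$. This can be tested at each embedding into each $\overline{\mathbb Q}_\ell$, which gives setting (c).

In all settings, Corollary 2.3 shows that $R_{\mathbb K}=R\otimes\mathbb K$ is the coordinate ring of $\Phi$.

The $C$-conjugacy class of any $\lambda\in Y$ is $\overline W$-stable, so its dominant diagonal representative is $\overline W$-fixed. For this representative, in settings (a) and (b), $R_\lambda$ is given by (3.1) with $C$ replaced by the centralizer $C_\lambda$ of $\lambda$. It follows that pullback sends $R$ into $R_\lambda$ in all three settings.

### 3.2. The divisors $D_\lambda$

Write $\nu=|\cdot|$. We identify irreducible Weil group representations with supercuspidal representations. Constituents belonging to different factors of $G$ are regarded as non-isomorphic.

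Let a parameter have irreducible constituents $\rho_1,\dots,\rho_r$. Let $\mathbb T\simeq\mathbb G_m^r$ be the product of their sets of unramified twists. The corresponding component of $\Phi$ is the quotient of $\mathbb T$ by the product of symmetric groups permuting equal factors. The components of $\Phi_\lambda$ above it are quotients of $\mathbb T$ by Young subgroups.

All these components are smooth and have factorial coordinate rings. The map $\Phi_\lambda\to\Phi$ is finite, and it is étale over the multiplicity-free parameters.

A monodromy operator maps the $\rho$-isotypic part to the $\rho\nu$-isotypic part. So a graded parameter lies in $D_\lambda$ exactly when it has constituents $\rho$ and $\rho\nu$ with
$$\deg\rho\le\deg\rho\nu.\tag{3.2}$$
The preimage of $D_\lambda$ in $\mathbb T$ is therefore a union of smooth hypersurfaces $\rho_j\nu\simeq\rho_{j'}$. In particular, $D_\lambda$ is empty or of pure codimension one.

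Put $D=D_0\subset\Phi$. Let $D^\circ\subset D$ consist of the multiplicity-free parameters containing exactly one pair $(\rho,\rho\nu)$. From the description on $\mathbb T$ we see that:

* $D^\circ$ is open and dense in $D$;
* $D$ is smooth along $D^\circ$;
* the points of $D_\lambda$ above $D^\circ$ are dense in $D_\lambda$.

### 3.3. The classification of irreducible representations

We recall what we need from [Ze] and [Ku]. A segment $\Delta=[a,b]_\rho=\{\rho\nu^a,\dots,\rho\nu^b\}$ defines an essentially square-integrable representation $\delta(\Delta)$. Its Weil–Deligne representation is $S(\Delta)=\bigoplus_{k=a}^b\rho\nu^k$, with $N$ raising $k$ by one.

The segment $[a,b]_\rho$ *precedes* $[a',b']_\rho$ if $a<a'\le b+1$ and $b<b'$. Two segments are *linked* if one precedes the other.

**(Z1)** Suppose that $\Delta_i$ does not precede $\Delta_j$ for $i<j$. Then $\delta(\Delta_1)\times\dots\times\delta(\Delta_r)$ has a unique irreducible quotient, and it corresponds to $\bigoplus S(\Delta_i)$.

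**(Z2)** If the segments are pairwise unlinked, this product is irreducible, generic and independent of the order. Each parameter belongs to exactly one generic irreducible representation.

**(Z3)** The generic representation $\delta([0,1]_\rho)$ is a quotient of $\rho\times\rho\nu$. The irreducible quotient of $\rho\nu\times\rho$ is not generic.

## 4. Proof of Theorem A

### 4.1. Projective generators

Let $\Gamma_\lambda$ represent $\mathrm{Wh}$ on $\mathrm{Rep}_{\phi_\lambda}(M_\lambda)$, and put
$$P_\lambda=i_\lambda(\Gamma_\lambda),\qquad P_0=\Gamma.$$
By (W4), $\mathrm{Hom}_G(P_\lambda,V)$ is the module of Whittaker coinvariants of the $\phi_\lambda$-component of the opposite Jacquet module of $V$. This functor is exact and commutes with direct sums. So $P_\lambda$ is finitely generated and projective.

The object $P_\lambda$ lies in $\mathrm{Rep}_\phi(G)$, and $R$ acts on it through $R\to R_\lambda=\mathrm{End}(\Gamma_\lambda)$. Indeed, $P_\lambda$ is $\Lambda$-torsion-free, so both claims can be checked over $\mathbb K$. There they express the compatibility of the Bernstein centre with induction.

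Every pair consisting of a standard Levi subgroup and an $\Omega$-parameter of it inducing $\phi$ has the form $(M_\lambda,\phi_\lambda)$. Hence (W2) shows that the $P_\lambda$ generate $\mathrm{Rep}_\phi(G)$.

By (W3), Corollary 2.3 and Theorem 3.2, we have $R_\lambda$-linear identifications
$$\mathrm{Wh}(P_\lambda)\simeq\mathrm{Wh}(\Gamma_\lambda)=\mathrm{End}(\Gamma_\lambda)=R_\lambda.\tag{4.1}$$
Proposition 2.2 now gives injections, compatible with composition,
$$\mathrm{Wh}:\mathrm{Hom}_G(P_\lambda,P_\mu)\hookrightarrow\mathrm{Hom}_R(R_\lambda,R_\mu).\tag{4.2}$$
By Morita theory, it remains to show that the image of (4.2) is $\mathcal A_\phi(\lambda,\mu)$. The equivalence will then be $V\mapsto(\mathrm{Hom}_G(P_\lambda,V))_\lambda$.

### 4.2. Reduction to codimension one

If $P,P'$ are finitely generated projective objects of $\mathrm{Rep}_\phi(G)$, then
$$\mathrm{Hom}_G(P,P')\otimes\mathbb K\ \text{ is a finitely generated projective }R_{\mathbb K}\text{-module}.\tag{4.3}$$
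To see this, use the progenerator $i_Q(\sigma\otimes\mathbb K[M/M^0])$ of each Bernstein component [Re, VI.10]. Here $\sigma$ is supercuspidal and $M^0$ is generated by the compact subgroups of $M$. Its invariants under a compact open subgroup are finite free over $\mathbb K[M/M^0]$. That ring is finite flat over the corresponding factor of $R_{\mathbb K}$, by §3.2. The module in (4.3) is a summand of a finite sum of such spaces of invariants.

For $x\in\Phi$, let $\mathcal O_x$ be the completed local ring of $\Phi$ at $x$, and write $\hat P=P\otimes_R\mathcal O_x$. Let $\mathcal C_x$ be the category of finitely generated smooth $\mathcal O_x[G]$-modules in $\mathrm{Rep}_\phi(G)$ on which the centre acts through $R\to\mathcal O_x$. We have
$$\mathrm{Hom}_{\mathcal C_x}(\hat P,\hat P')=\mathrm{Hom}_G(P,P')\otimes_R\mathcal O_x.$$
So $\mathcal C_x$ is the category of finite modules over a finite $\mathcal O_x$-algebra, and it has projective covers. Its simple objects are the irreducible $\mathbb K$-representations with parameter $x$.

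This algebra has **finite global dimension**. Indeed, irreducible $\mathbb K$-representations have finite projective dimension [SS, II.3], and this is preserved by the flat extension $R_{\mathbb K}\to\mathcal O_x$. The global dimension of a finite algebra over a noetherian local ring is the largest projective dimension of a simple module.

**Lemma 4.1.** *Let $P,P'$ be finitely generated projective objects of $\mathrm{Rep}_\phi(G)$.*

1. *After tensoring with $\mathbb K$, the cokernel of $\mathrm{Hom}_G(P,P')\to\mathrm{Hom}_R(\mathrm{Wh}P,\mathrm{Wh}P')$ is supported on $D$.*
2. *An $R$-linear map $h:\mathrm{Wh}P\to\mathrm{Wh}P'$ comes from a morphism $P\to P'$ if and only if, for every $x\in D^\circ$, its completion comes from a morphism $\hat P\to\hat P'$ in $\mathcal C_x$.*

*Proof.* If $x\notin D$, the only irreducible representation with parameter $x$ is generic, by (Z2). So $\hat\Gamma$ is a progenerator of $\mathcal C_x$. Its endomorphism ring is $\mathcal O_x$, so $\mathrm{Wh}$ is a fully faithful functor from $\mathcal C_x$ to $\mathcal O_x$-modules. This proves (1).

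The condition in (2) is clearly necessary. Suppose that it holds. By (1), $h$ is a rational section of the vector bundle (4.3) on $\Phi$, regular outside $D$. By faithful flatness of completion, it is also regular along $D^\circ$. Since $\Phi$ is smooth and $D\setminus D^\circ$ has codimension at least two, it is regular everywhere.

Thus $h=\mathrm{Wh}(f)$ for some $f:P\to P'_{\mathbb K}$. By Proposition 2.2(2), $f$ takes values in $P'$. ∎

### 4.3. The computation at a point of $D^\circ$

Fix $x\in D^\circ$, with constituents $\rho,\rho\nu,\rho_3,\dots,\rho_r$. Put $\mathcal O=\mathcal O_x$, and let $t\in\mathcal O$ be an equation of $D$. It is a prime element because $D$ is smooth at $x$. There are exactly two irreducible representations with parameter $x$: a generic one $\pi_g$ and a non-generic one $\pi_d$.

Since $\Phi_\lambda\to\Phi$ is étale over $x$, we have $R_\lambda\otimes_R\mathcal O=\prod_y\mathcal O$, where $y$ runs over the points of $\Phi_\lambda$ above $x$. Accordingly,
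$$\hat P_\lambda=\bigoplus_yP_y,\qquad\mathrm{Wh}(P_y)=\mathcal O,\qquad J_\lambda\otimes_R\mathcal O=\bigoplus_yJ_y,$$
where
$$J_y=t\mathcal O\ \text{ if }y\in D_\lambda,\qquad J_y=\mathcal O\ \text{ if }y\notin D_\lambda.\tag{4.4}$$

**Lemma 4.2.** *The object $P_y$ is the projective cover of $\pi_g$ if $y\in D_\lambda$, and of $\pi_d$ otherwise.*

*Proof.* The injection (4.2) stays injective after completion, so $\mathrm{End}(P_y)=\mathcal O$. Hence $P_y$ is an indecomposable projective object and has a unique simple quotient.

Let $\sigma_y$ be the generic irreducible representation of $M_\lambda$ with parameter $y$. It is a quotient of $\Gamma_\lambda\otimes\mathbb K$ on which $R_\lambda$ acts by evaluation at $y$. So $i_\lambda(\sigma_y)$ is a quotient of $P_y$.

By (Z2), we may move $\rho_3,\dots,\rho_r$ past the other factors. This gives $i_\lambda(\sigma_y)\simeq\kappa\times\rho_3\times\dots\times\rho_r$, where
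$$\kappa=\begin{cases}\delta([0,1]_\rho)&\text{if }\deg\rho=\deg\rho\nu,\\ \rho\times\rho\nu&\text{if }\deg\rho<\deg\rho\nu,\\ \rho\nu\times\rho&\text{if }\deg\rho>\deg\rho\nu.\end{cases}$$
By (Z2) and (Z3), $\pi_g$ is a quotient in the first two cases. In the third case, (Z3) and (W3) give a nonzero quotient with zero Whittaker coinvariants, so $\pi_d$ is a quotient. Now compare with (3.2). ∎

**Lemma 4.3.** *Let $y\in\Phi_\lambda$ and $y'\in\Phi_\mu$ lie above $x$. The image of $\mathrm{Hom}(P_y,P_{y'})$ in $\mathrm{End}_{\mathcal O}(\mathcal O)=\mathcal O$ is*
$$\{a\in\mathcal O:aJ_y\subset J_{y'}\}.$$

*Proof.* Let $P_g$ and $P_d$ be the projective covers of $\pi_g$ and $\pi_d$. Lemma 4.2 for $\lambda=0$ gives $P_g\simeq\hat\Gamma$.

If $P_y\simeq P_g$, the image is $\mathcal O$, because $\hat\Gamma$ represents $\mathrm{Wh}$. If $P_y\simeq P_{y'}\simeq P_d$, the image is again $\mathcal O$. By (4.4), it remains to show that the image $\mathfrak a$ of $\mathrm{Hom}(P_d,P_g)$ is $t\mathcal O$.

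By (4.3), $\mathfrak a$ is a free $\mathcal O$-module, hence a principal ideal. By Lemma 4.1(1), it contains a power of $t$. So $\mathfrak a=t^k\mathcal O$ for some $k$. We have $k\ge1$, since $P_d\not\simeq P_g$. Therefore
$$\mathrm{End}(P_d\oplus P_g)=\begin{pmatrix}\mathcal O&\mathcal O\\t^k\mathcal O&\mathcal O\end{pmatrix}.$$
This ring has finite global dimension by §4.2.

For $0\le j\le k$, consider the left module of column vectors
$$L_j=\begin{pmatrix}\mathcal O\\ t^j\mathcal O\end{pmatrix}.$$
These modules are indecomposable and pairwise non-isomorphic, because every map between them is a scalar in $\mathrm{Frac}\,\mathcal O$. The indecomposable projective modules are $L_0$ and $L_k$. For $0<j<k$, the map $(u,v)\mapsto u+t^jv$ gives an exact sequence
$$0\to L_{k-j}\to L_k\oplus L_0\to L_j\to0.$$
If $k\geq2$, the successive syzygies of $L_1$ are thus $L_{k-1},L_1,L_{k-1},\dots$, and none is projective. This contradicts finite global dimension. Hence $k=1$. ∎

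*End of the proof of Theorem A.* Let $h:R_\lambda\to R_\mu$ be $R$-linear. By Lemmas 4.1 and 4.3, $h$ lies in the image of (4.2) if and only if
$$h(J_\lambda\otimes_R\mathcal O_x)\subset J_\mu\otimes_R\mathcal O_x\qquad\text{for all }x\in D^\circ.$$
This holds if $h(J_\lambda)\subset J_\mu$. Conversely, if it holds, every element of $h(J_\lambda)$ vanishes at the points of $D_\mu$ above $D^\circ$. These points are dense in $D_\mu$, so $h(J_\lambda)\subset J_\mu$. ∎

## 5. Proof of Theorem B

### 5.1. Construction of $E$

**Lemma 5.1.** *Composition with $\xi$ is a bijection $Y'\to Y$. For $\lambda=\xi\lambda'$, it induces a bijection $\Phi'_{\lambda'}\to\Phi_\lambda$ that identifies $R_\lambda$ with $R'_{\lambda'}$ and $D_\lambda$ with $D'_{\lambda'}$. These bijections commute with forgetting the grading.*

*Proof.* Choose $\varphi_0'$ and $\varphi_0$ as in Lemma 3.1. After conjugating $\xi$ by an element of $C(\mathbb K)$, we may assume that $\xi:C'\to C$ preserves the pinnings. It is then an isomorphism of the split models over $\Lambda$.

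Put $z(w)=\xi(\varphi_0'(w))\,\varphi_0(w)^{-1}$. This element lies in $C$, because $\xi\varphi_0'$ and $\varphi_0$ both extend $\phi$. It preserves the pinning, so it is central in $C$. Thus $\xi:C'\to C$ is $\overline W$-equivariant, $z$ is a smooth cocycle of $\overline W$ in the centre of $C$, and
$$\xi\circ(c'\varphi_0')=\xi(c')\,z\,\varphi_0.\tag{5.1}$$

The map $c'\mapsto\xi(c')z$ is a bijection on smooth cocycles, compatible with conjugation. It preserves semisimplicity in both directions, as one sees on a subgroup of finite index acting trivially on $C$. It also matches the cocycles with values in $C'_{\lambda'}$ and in $C_\lambda$, when $\lambda'$ is diagonal and $\overline W$-fixed. This gives the bijection $Y'\to Y$ and isomorphisms of varieties $\Phi'_{\lambda'}\to\Phi_\lambda$.

Monodromy operators are fixed by $\phi(\Omega)$, so they lie in $\mathrm{Lie}\,C$. The same holds for $G'$. The isomorphism $d\xi:\mathrm{Lie}\,C'\to\mathrm{Lie}\,C$ intertwines the adjoint actions of $(\varphi',\lambda')$ and $(\xi\varphi',\lambda)$. So $D'_{\lambda'}$ corresponds to $D_\lambda$.

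It remains to compare the rings. The centre of $C$ is the permutation torus $\prod_j\mathbb G_m$. By Shapiro's lemma, the class of $z$ is determined by the characters $w\mapsto z(w)_j$ of the stabilizers of the indices $j$.

On a subgroup of finite index we have $\xi(1,w)=(z(w),w)$, and the eigenvalues of $z(w)$ are the scalars $z(w)_j$. Since $\xi$ is integral and $\Lambda$ is integrally closed, the above characters take values in $\Lambda^\times$. After conjugating $\xi$ by a central element of $C(\mathbb K)$, we may therefore assume that $z$ takes values in $C(\Lambda)$.

In settings (a) and (b), formula (5.1) now defines an isomorphism of $\Lambda$-schemes
$$Z^1(W^0,C'_{\lambda'})\simeq Z^1(W^0,C_\lambda),$$
equivariant for $C'_{\lambda'}\simeq C_\lambda$. By (3.1), it identifies $R_\lambda$ with $R'_{\lambda'}$.

In setting (c), fix an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_\ell$. The centralizer of an $I_F^\ell$-parameter extending $\phi'$ is its group of fixed points in $C'$, and similarly for $G$. So $\xi$ satisfies the hypotheses of setting (a) for each such parameter. It therefore preserves integrality at every embedding, as required. ∎

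Lemma 5.1 gives an isomorphism of categories $\mathcal A_{\phi'}\simeq\mathcal A_\phi$. Let $E$ be the equivalence that it induces through Theorem A. It is linear over the identification $R'\simeq R$. Under Theorem A, the functor $\mathrm{Wh}=\mathrm{Hom}_G(P_0,-)$ is evaluation at the object $0$. This proves property (2).

### 5.2. Parabolic induction

The restriction of $\xi$ to the centralizers of $\lambda'$ and $\lambda$ is integral and induces $C'_{\lambda'}\simeq C_\lambda$. So $E_\lambda$ is defined.

Put $M=M_\lambda$. Let $\mu$ be an object of $\mathcal A_{\phi_\lambda}$, and let $P^M_\mu$ be the corresponding projective representation of $M$. Put $\tilde\mu=n\lambda+\mu$. Choose $n$, depending on $\mu$, so large that the grading by $\tilde\mu$ orders the $(\lambda,\mu)$-bigraded pieces lexicographically, for both $G$ and $G'$. Then $M_{\tilde\mu}$ is the Levi subgroup of $M$ attached to $\mu$.

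Transitivity of induction gives an $R_{\tilde\mu}$-linear isomorphism
$$\alpha_\mu:i_\lambda(P_\mu^M)\simeq P_{\tilde\mu}.$$
By (W3) and (4.1), the Whittaker coinvariants of both sides are identified with $R_{\tilde\mu}$. So $\mathrm{Wh}(\alpha_\mu)$ is multiplication by a unit of $R_{\tilde\mu}$. We rescale $\alpha_\mu$ to make this unit equal to $1$.

The isomorphism (W3) is natural. Hence, under the $\alpha_\mu$, the functor $i_\lambda$ sends the morphism given by a linear map $h:R_{\tilde\mu_1}\to R_{\tilde\mu_2}$ to the morphism given by the same map $h$. The same description holds for $G'$.

Therefore $E\circ i_{\lambda'}$ and $i_\lambda\circ E_\lambda$ are isomorphic on the full subcategory formed by the projective generators. Both functors are exact and commute with direct sums, so they are isomorphic. This proves property (3).

### 5.3. The Langlands transfer

Let $\varphi$ extend $\phi$, let $N$ be a monodromy operator for $\varphi$, and let $\lambda$ be a cocharacter centralizing both. Consider the following condition.

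> $(*)$ There is no nonzero $X\in\mathrm{Lie}\,\hat G$ with $\lambda$-weights $\le0$ such that $[N,X]=0$ and $\mathrm{Ad}\,\varphi(w)X=|w|^{-1}X$ for all $w$.

Decompose each graded piece of $(\varphi,N)$ into representations $S(\Delta)$. A component $S([a',b']_\rho)\to S([a,b]_\rho)$ of such an $X$ lowers exponents by one and commutes with $N$. It is therefore determined by its restriction to $\rho\nu^{a'}$.

A nonzero component exists exactly when $a\le a'-1\le b$ and $N^{b'-a'+1}$ kills $\rho\nu^{a'-1}$ in the target. The last condition means $b<b'$. So a nonzero component $S(\Delta')\to S(\Delta)$ exists exactly when $\Delta$ precedes $\Delta'$. Its $\lambda$-weight is $\deg\Delta-\deg\Delta'$. Thus $(*)$ is equivalent to
$$\Delta\text{ precedes }\Delta'\ \Longrightarrow\ \deg\Delta>\deg\Delta'.$$

This has two consequences.

* Every $(\varphi,N)$ admits a $\lambda$ satisfying $(*)$: place the segments in distinct degrees, in a suitable order.
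* If $(*)$ holds, segments of the same degree are unlinked. By (Z1) and (Z2), $\pi(\varphi,N)$ is then the unique irreducible quotient of $i_\lambda(\sigma)$, where $\sigma$ is the generic irreducible representation of $M_\lambda$ with parameter $\varphi$.

Now let $\pi'=\pi(\varphi',N')$, with $\varphi'$ extending $\phi'$. Choose $\lambda'$ satisfying $(*)$, and let $\sigma'$ be the corresponding generic representation of $M'_{\lambda'}$. Put
$$(\varphi,N,\lambda)=(\xi\varphi',\,d\xi(N'),\,\xi\lambda').$$
Any $X$ as in $(*)$ is fixed by $\phi(\Omega)$, so it lies in $\mathrm{Lie}\,C\simeq\mathrm{Lie}\,C'$. Hence $(\varphi,N,\lambda)$ also satisfies $(*)$.

The object $E_\lambda(\sigma')$ is an irreducible $\mathbb K$-representation, since $E_\lambda$ is a $\Lambda$-linear equivalence. It is generic by property (2). Its parameter is $\varphi$, because $E_\lambda$ is linear over $R'_{\lambda'}\simeq R_\lambda$. So $E_\lambda(\sigma')\simeq\sigma$ by (Z2).

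By property (3), $E(\pi')$ is an irreducible quotient of $E(i_{\lambda'}\sigma')\simeq i_\lambda(\sigma)$. Therefore $E(\pi')\simeq\pi(\varphi,N)$. This proves property (1), and with it Dat's conjecture.

### 5.4. Uniqueness

Let $\Theta$ be a $\Lambda$-linear autoequivalence of $\mathrm{Rep}_\phi(G)$ that fixes the isomorphism class of every irreducible $\mathbb K$-representation. It acts trivially on the centre $R$, which is a ring of functions on $\Phi$. So it induces an autoequivalence of each $\mathcal C_x$ that fixes the simple objects.

Suppose that there is an isomorphism $\theta:\mathrm{Wh}\circ\Theta\simeq\mathrm{Wh}$. We show that $\Theta\simeq\mathrm{id}$.

Let $x\in D^\circ$. Each $P_y$ is the projective cover of a simple object, so there is an isomorphism $\Theta P_y\simeq P_y$. The Whittaker coinvariants of both sides are free of rank one over $\mathcal O_x$. After multiplication by a unit, this isomorphism therefore induces $\theta_{P_y}$.

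By Lemma 4.1(2), $\theta_{P_\lambda}$ and its inverse lift to morphisms between $\Theta P_\lambda$ and $P_\lambda$. By Proposition 2.2(1), these lifts are mutually inverse and commute with all morphisms between the $P_\lambda$. Since the $P_\lambda$ are projective generators, $\Theta\simeq\mathrm{id}$.

It remains to show that $\theta$ always exists in setting (b). The functor $\mathrm{Wh}\circ\Theta$ is represented by the finitely generated projective object $\Gamma_1=\Theta^{-1}\Gamma$. All irreducible quotients of $\Gamma_1$ are generic. The quotient of $\Gamma_1$ by the sum of the images of $\Gamma$ is finitely generated and killed by $\mathrm{Wh}$, so it is zero.

Hence $\Gamma_1$ is a summand of some $\Gamma^m$, and $\Gamma_1\simeq\Gamma\otimes_RL$ for a finitely generated projective $R$-module $L$. Since $\mathrm{End}(\Gamma_1)=R$, the module $L$ is invertible. In setting (b) the ring $R$ is factorial by §3.2, so $L$ is free. Thus $\Gamma_1\simeq\Gamma$, which gives $\theta$.

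If $E_1$ is a second equivalence as in property (4), apply the above to $\Theta=E_1\circ E^{-1}$. This proves property (4) and completes the proof of Theorem B. ∎
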